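\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\OO}{\mc{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\title{Higher normality of smooth surfaces in projective four-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Severi's theorem on linear normality to hypersurfaces of every degree: for each $k$, the smooth complex surfaces in $\PP^4$ that are not $k$-normal have bounded degree. The same bound holds for smooth varieties of codimension two in every higher dimension.
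\end{abstract}

\maketitle

\section{Introduction}

A subvariety $X$ of complex projective space is \emph{$k$-normal} if the hypersurfaces of degree $k$ cut out a complete linear system on it, i.e., if $H^1(I_X(k))=0$. Severi proved that the projected Veronese surface is the only smooth surface in $\PP^4$ that is not $1$-normal, \cite{Sev}. For $k\geq 2$ there are other exceptions, such as the abelian surfaces of degree $10$. So the natural extension of Severi's theorem is a finiteness statement.

\begin{ques}\label{ques}
For fixed $k$, do the smooth surfaces in $\PP^4$ that are not $k$-normal form finitely many families?
\end{ques}

For curves in $\PP^3$ the answer is negative for every $k\geq 1$. In higher dimensions, Zak generalized Severi's theorem, \cite{Zak}, and Peskine and Van de Ven asked for analogues with $k\geq 2$. Such analogues are proved in \cite{PLS}, \cite{Ein}, \cite{AO} and \cite{Br}; for threefolds see \cite{DMS}. These require the dimension to be large in terms of $k$, and they do not apply to surfaces. For surfaces the model result is the theorem of Ellingsrud and Peskine, which bounds the degree of the smooth surfaces in $\PP^4$ that are not of general type, \cite{EP}. We know of no published answer to Question~\ref{ques} for any $k\geq 2$.

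We answer it for every $k$.

\begin{thm}\label{thm-main}
For every integer $k\geq 1$ there is an integer $d(k)$ such that every smooth surface in $\PP^4$ of degree at least $d(k)$ is $j$-normal for all $j\leq k$.
\end{thm}

\begin{cor}\label{cor-dim}
For every $n\geq 2$, every smooth $n$-dimensional variety in $\PP^{n+2}$ of degree at least $d(k)$ is $k$-normal.
\end{cor}

The classical lifting theorems, e.g., \cite{Me}, concern a general hyperplane section. The next statement allows any section, however singular or nonreduced.

\begin{cor}\label{cor-lift}
Let $S\subset\PP^4$ be a smooth surface of degree at least $d(k)$, and let $Q$ be a form of degree $q$ not vanishing on $S$. Every form of degree at most $q+k$ that vanishes on the scheme $S\cap V(Q)$ is congruent modulo $Q$ to a form vanishing on $S$.
\end{cor}

The proof is by contradiction and gives no explicit value of $d(k)$. It has three steps.

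First, Section~\ref{sec-one} treats surfaces whose sectional genus is comparable to the square of the degree. These lie on hypersurfaces of bounded degree, and the argument refines that of \cite{EP}; see also \cite{EFG}.

Second, for the remaining surfaces, a section of $\OO_S(k)$ lifts $S$ to a fourfold. In Section~\ref{sec-two}, counting functions along $S$ bounds the degree of this fourfold. The bound forces the section to be a ratio $R/Q$ of forms of degree less than $2k$. Thus the curve $S\cap V(Q)$ lies on the surface $V(Q,R)$.

Third, Section~\ref{sec-three} shows that this is impossible. Most of the work is there, because nothing is known about the singularities of the curve or of the surface.

\section{The first step}\label{sec-one}

Let $S\subset \PP^4$ be a smooth surface of degree $d$, with hyperplane class $H$, canonical class $K$ and normal bundle $\mc N$. Set $L=c_1(\mc N)=K+5H$. The bundle $\mc N$ is globally generated, and $c_2(\mc N)=d^2$ by the self-intersection formula. Hence $L$ is nef, $L^2\geq d^2$ and $LH\geq d^{3/2}$. For nef classes on any surface, the Hodge index theorem gives
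\begin{equation}\label{eq-hodge}
A^2\,(BC)\leq 2\,(AB)(AC).
\end{equation}

From now on $S$ runs through a sequence of surfaces with $d\to\infty$, and the index is suppressed. Fix a nonprincipal ultrafilter on the set of indices. Limits, and the symbols $O$ and $o$, are taken along it, and assertions are meant for almost all indices. Thus every bounded sequence of integers is constant. A sequence of varieties, divisors or sheaves is \emph{bounded} if it lies in a family of finite type. By Noetherian induction, bounded varieties have bounded normalizations and resolutions. On a bounded normal surface with a bounded nef and big line bundle $H$, adjunction gives
\begin{equation}\label{eq-curves}
|K\cdot\Gamma|=O(H\Gamma),\qquad -\Gamma^2\leq O(H\Gamma),
\end{equation}
uniformly for the integral curves $\Gamma$ with $H\Gamma>0$. Here $K$ is the canonical class of that surface, and the product is Mumford's.

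\begin{thm}\label{thm-one}
If $\lim LH/d^2>0$, then $S$ is $k$-normal for every fixed $k$.
\end{thm}

There are two preliminary lemmas.

\begin{lem}\label{lem-cast}
There is an absolute constant $a$ such that $h^0(\OO_S(m))\leq a\,m^3d^2/LH$ for all $m\geq 1$.
\end{lem}

\begin{proof}
A smooth hyperplane section $C$ has genus $p\leq d^2/2$, with $2p-2=LH-4d$. Castelnuovo's bound for the embedding by $|\OO_C(j)|$ gives $h^0(\OO_C(j))\leq 2+j^2d^2/2p$. Now sum over $j\leq m$.
\end{proof}

\begin{lem}\label{lem-line}
If $\mc N^*$ contains a line bundle $\OO_S(-M)$ with $MH=O(d)$, then $\lim LH/d^2>0$.
\end{lem}

\begin{proof}
We may assume the subsheaf is saturated. Then $\mc N$ surjects onto $I_W(M)$ with $W$ finite. This sheaf is globally generated, so $M$ is nef and $\deg W\leq M^2$. By \eqref{eq-hodge},
$$
d^2=M(L-M)+\deg W\leq ML\leq 2(MH)(LH)/d. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-one}]
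By Lemma~\ref{lem-cast}, the least degree $s$ of a hypersurface $Y\supset S$ is bounded. By minimality, $Y$ is integral and generically smooth along $S$. Take a bounded resolution $\widetilde Y\to Y$, an isomorphism over the smooth locus, on which the Jacobian ideal becomes $\OO(-\Sigma)$. Set $M=sH-\Sigma$; then $M-H$ is base point free. Let $\widetilde S$ be the strict transform of $S$. Its intersection number with any two bounded divisors is $O(d)$.

The differential of the equation of $Y$ gives a surjection $\mc N\to\OO(M)$ on $\widetilde S$. So, on $\widetilde S$,
$$
d^2=M(L-M)\leq ML\leq sHL.
$$
For $A=H$ or $A=M$, a general $F_A\in|A|$ is a smooth surface meeting $\widetilde S$ in an integral curve $C_A$. The geometric genus $p$ of $C_A$ satisfies $2p-2\geq K\cdot C_A$. Comparing with the arithmetic genus, computed on $F_A$, gives
\begin{equation}\label{eq-self}
\widetilde S^2H\geq d^2/s-O(d),\qquad \widetilde S^2M\geq d^2-O(d).
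\end{equation}
Put $\beta=\widetilde S-(d/s)H$. Then $\beta H^2=0$ and $-\beta^2H=O(d)$. The Hodge index theorem on $F_H$ gives $\beta MH=O(\sqrt d)$. On $F_M$ it then gives
$$
\widetilde S^2M\leq (\widetilde SMH)^2/MH^2=(d/s)^2MH^2+O(d^{3/2}).
$$
Since $MH^2=s^2-\Sigma H^2$, \eqref{eq-self} forces $\Sigma H^2=0$. So the singular locus of $Y$ has dimension at most $1$, and $F_H$ resolves a normal surface in $\PP^3$.

The divisor $C_H-jH$ on $F_H$ is nef and big for every fixed $j$. Indeed, it is nonnegative on the curves contracted by $H$. For every other integral curve, \eqref{eq-curves} and the Hodge index theorem give $|\beta\Gamma|=O(\sqrt d)\,H\Gamma$. By Kawamata--Viehweg vanishing, $H^0(F_H,jH)\to H^0(C_H,jH)$ is surjective. By normality, the source consists of forms of degree $j$. Also $C_H$ maps isomorphically to a smooth hyperplane section of $S$. Hence $H^1(I_S(j-1))\to H^1(I_S(j))$ is surjective for $0\leq j\leq k$, and $H^1(I_S(k))=0$.
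\end{proof}

\section{The second step}\label{sec-two}

\begin{thm}\label{thm-two}
Assume $LH=o(d^2)$, and let $g\in H^0(\OO_S(k))$ be a section that is not the restriction of a form. Then there are coprime forms $Q$ and $R$ with $0<\deg Q<k$, $Q|_S\neq 0$ and $Qg=R$ on $S$.
\end{thm}

The proof rests on an estimate for nef bundles.

\begin{prop}\label{prop-vol}
Let $E$ be a nef bundle of rank $2$ on a smooth projective surface, with Chern classes $c_1$ and $c_2>0$. Set $w=c_2/c_1^2\leq 1$. For every ample divisor $H$,
$$
\limsup_{m\to\infty}\frac{24}{m^4}\sum_{j\geq 0}h^0(\Sym^jE^*(mH))
\leq\Big(\frac32+\frac{3w}4-\frac{w^2}{32}\Big)\frac{(H^2)^2}{c_2}.
$$
\end{prop}

\begin{proof}
Let $p$ be the projection of $\PP(E)$, let $\xi$ be its nef tautological class, and set $\theta=\xi-c_1$. Then
$$
p_*(\theta\xi)=0,\qquad \theta\xi^2=\theta^2\xi=-c_2.
$$
The $j$th summand is $h^0(mH+j\theta)$. Intersecting with $\xi^2$ shows that it vanishes unless
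\begin{equation}\label{eq-range}
jc_2\leq m\,c_1H.
\end{equation}
So the limit is $4\int_0^\infty\vol(H+b\theta)\,db$.

By \cite{BFJ}, the derivative of $\vol$ at a big class $M$ in the direction $\xi$ is $3\langle M^2\rangle\xi$. Here $\langle M^2\rangle\xi$ is the supremum of $\widetilde P^2\xi$, taken over nef classes $\widetilde P$ on birational models such that $M-\widetilde P$ is effective. Set it equal to $0$ if $M$ is not big. Integrating in the direction $-\xi$, the limit becomes
\begin{equation}\label{eq-int}
12\int_0^\infty\!\!\int_0^\infty\langle(A+b\theta)^2\rangle\xi\;db\,da,\qquad A=H-ac_1.
\end{equation}

Fix $a$, $b$ and $\widetilde P$, and let $P$ be the image of $\widetilde P$ on $\PP(E)$. Then $\widetilde P^2\xi\leq P^2\xi$. Write $P=P_1+b'\theta$, where $0\leq b'\leq b$. Write the horizontal part of the effective divisor $A+b\theta-P$ as $B+(b-b')\theta$. Intersecting with $\xi\cdot p^*\Gamma$ for curves $\Gamma$ shows that $P_1$ and $B$ are nef. Intersecting with $\xi^2$ gives $Bc_1\geq(b-b')c_2$. Also $A-P_1-B$ is effective, so only big classes $A$ contribute.

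Let $A_+$ be the positive part of $A$, and set $x=A_+^2$ and $y=A_+c_1$. Then $(P_1+B)^2\leq x$ and $(P_1+B)c_1\leq y$. By \eqref{eq-hodge},
$$
P_1^2\cdot (P_1+B)c_1\leq (P_1+B)^2\cdot P_1c_1,
\qquad\text{so}\qquad P_1^2\leq x\,(1-Bc_1/y).
$$
Put $\beta=bc_2/y$ and $\beta'=b'c_2/y$. Since $y^2\geq xc_1^2$,
$$
P^2\xi=P_1^2-b'^2c_2\leq x\,(1-\beta+\beta'-\beta'^2/w).
$$
The maximum of the last factor over $\beta'\in[0,\beta]$ is $1-\beta^2/w$ for $\beta\leq w/2$, and $1+w/4-\beta$ otherwise. Its positive part has integral $\frac12+\frac w4-\frac{w^2}{96}$. So the inner integral in \eqref{eq-int} is at most this number times $xy/c_2$. Finally, $dx/da=-2y$, so $\int xy\,da=(H^2)^2/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-two}]
The section $g$ embeds $S$ in the total space of $\OO_{\PP^4}(k)$. The normal bundle $\widetilde{\mc N}$ is globally generated, and it is an extension of $\mc N$ by $\OO_S(k)$. Give the fiber coordinate $x_5$ weight $k$. Let $\Psi(x_0,\dots,x_5)$ be a nonzero weighted form of least degree $\delta$ vanishing on $S$. It is irreducible, and its differential is nonzero along $S$. The number of weighted forms of degree $m$ grows as $m^5$, so Lemma~\ref{lem-cast} gives $\delta^2=O(d^2/LH)$. Hence
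\begin{equation}\label{eq-delta}
\delta^2=o(d),\qquad \delta\,LH=o(d^2).
\end{equation}

The image of $d\Psi:\widetilde{\mc N}\to\OO_S(\delta)$ is $I_W(M)$, with $W$ finite, $M$ nef, $\delta H-M$ effective and $\deg W\leq M^2$. Let $E$ be the kernel twisted by $M$. Taking an exterior power of the normal sequence, as in \cite{Cl} and \cite{BS}, gives a map $\bigwedge^2\widetilde{\mc N}\to E$ that is surjective off $W$. So $E$ is nef. Its Chern classes are
$$
c_1=L+kH+M,\qquad c_2=d^2+kLH+M^2-\deg W=(1+o(1))\,d^2.
$$
By \cite{EP}, $S$ is of general type, so $K^2\leq 3c_2(S)$ by \cite{Mi}. Therefore
$$
d^2=10d+5HK+K^2-c_2(S)\leq\tfrac23L^2+o(d^2).
$$
It follows that $w=c_2/c_1^2\leq\frac23+o(1)$.

The weighted forms of degree $m$ modulo $\Psi$ have dimension asymptotic to $\delta m^4/24k$. Filter them by their order $j$ at the generic point of $S$, where $V(\Psi)$ is smooth. The derivations $\Psi_a\partial_b-\Psi_b\partial_a$ are tangent to $V(\Psi)$, and off $W$ they generate the subsheaf $E(-\delta)$ of $\widetilde{\mc N}$. Applying $j$ of them shows that the leading term of a form of order $j$ is a regular section of $\Sym^jE^*(m+j\delta)$. By \eqref{eq-range} and \eqref{eq-delta}, this is possible only if $j\delta\leq o(1)\,m$. Proposition~\ref{prop-vol} now gives
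$$
\delta/k\leq \tfrac32+\tfrac12-\tfrac1{72}+o(1)<2.
$$
Hence $\Psi=Qx_5-R$. If $Q=0$, then $dR$ contradicts Lemma~\ref{lem-line}. Since $g$ is not a form, $Q$ is not constant. Irreducibility shows that $Q$ and $R$ are coprime, and minimality shows that $Q|_S\neq0$.
\end{proof}

\section{The third step}\label{sec-three}

\begin{thm}\label{thm-three}
Let $Q$ and $R$ be coprime forms of fixed positive degrees, with $Q|_S\neq 0$. If $R$ vanishes on the scheme $S\cap V(Q)$, then $\lim LH/d^2>0$.
\end{thm}

Set $q=\deg Q$, $D=\dv(Q|_S)$ and $T_n=V(Q^n,R^n)$. Then $nD\subset T_n$, and the degree of $T_n$ is quadratic in $n$. We construct a subscheme of $T_n$ that has degree linear in $n$, has little cohomology, and still contains most of $nD$. Its tangent directions give a line subsheaf of $\mc N^*$ along a thick curve. Bogomolov's inequality then extends this subsheaf to $S$, by the method used in \cite{Re} and \cite{Ser} to extend pencils from divisors.

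Integers such as $n,m,i,j$ are fixed before $d\to\infty$, and the terms $o(d)$ may depend on them. The constants $c,c_0,c_1$ below do not. For a divisor $F\geq 0$ on $S$, $I_F$ is its ideal in $\PP^4$. For an ideal $\mf a$ on $\PP^4$, $\dv\mf a$ is the divisorial part of $\mf a\OO_S$.

\subsection*{Divisors on $S$}
For a real divisor $v$, let $v_+$ be its effective part and set $\|v\|^2=2(Hv)^2/d-v^2$. By the Hodge index theorem this is a Euclidean seminorm, and $|uv|\leq\|u\|\|v\|$. Distinct curves meet nonnegatively, so
\begin{equation}\label{eq-plus}
v\cdot v_+\leq v_+^2.
\end{equation}
In particular, if $v\geq0$, $a\geq 0$ and $t=(v-aD)_+$, then
\begin{equation}\label{eq-cut}
\|t\|^2\leq\|v\|\|t\|+aq\,Hv+2(Hv)^2/d.
\end{equation}

\begin{lem}\label{lem-num}
Let $V\geq0$ and $A$ be divisors on $S$. Let $\mc B\subset\OO_V(-A)$ have finite colength, with $h^1(\mc B(m))=o(d)$. Then for all real divisors $0\leq v\leq V$,
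\begin{equation}\label{eq-num1}
Av+v^2/2\leq(m+3)Hv+o(d).
\end{equation}
If $A=P-V$ with $V\leq P\leq nD$, then
\begin{equation}\label{eq-num2}
\|V\|^2+LV\leq 2(nD-P)V+2(m+3)HV+o(d).
\end{equation}
\end{lem}

\begin{proof}
For integral $v$, $\chi(\OO_v(mH-A))\geq-h^1(\mc B(m))$. By Riemann--Roch this gives \eqref{eq-num1} with $Lv/2$ added on the left. Taking $v=V$ and using $HV\leq nqd$ gives \eqref{eq-num2}.

For real $v=\sum v_\Gamma\Gamma$, round the coefficients independently at random, preserving their means, and take expectations. The left side of \eqref{eq-num1} acquires the term $\frac12\sum(\sigma_\Gamma\Gamma^2+v_\Gamma L\Gamma)$, where $\sigma_\Gamma\leq v_\Gamma$ is the variance. This term is nonnegative, since $L\Gamma\geq0$ and $\Gamma^2+L\Gamma\geq0$.
\end{proof}

\subsection*{The components of $T_1$}
Let $\pi:U\to\PP^2$ be the projection from a general line. The line misses $S$ and $T_1$, and $S\to\PP^2$ is \'etale at the generic points of $D$. Let $\Lambda$ be the normalization of an irreducible component $\Lambda_0$ of $T_1$. The objects below depend on $\Lambda$, though the notation usually omits it.

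The map $\rho:\Lambda\to\PP^2$ is finite and flat. So is
$$
\nu:X=U\times_{\PP^2}\Lambda\to U.
$$
Identify $X$ with the total space of $\OO_\Lambda(H)^{\oplus2}$, in such a way that the tautological section has ideal $\mf m=(y,z)$. The complete local ring of $\PP^4$ at the generic point of $\Lambda_0$ is then $\CC(\Lambda)[[y,z]]$. The surface $\nu^{-1}S$ is Cohen--Macaulay. It is regular at the generic points of $\nu^{-1}D$, being \'etale over $\Lambda$ there.

For every Weil divisor $P$ on $\Lambda$, $\rho_*\OO(P)$ is locally free. So tensoring with it creates no embedded points, and the inclusions below can be checked at generic points. Also $\rho_*\OO_\Lambda$ is a subbundle of $\OO(m)^r$ with $m$ and $r$ bounded. Hence $\nu_*\nu^*\mc F\subset\mc F(m)^r$ for every $\mc F$.

Fix $c\geq q,\deg R$ with $\big(\sqrt{(Q,R)}\big)^{c}\subset(Q,R)^2$. Choose a form $f$ of bounded degree that vanishes on the other components of $T_1$, but not on $\Lambda_0$ or on $S$. Set
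$$
F_\Lambda=\dv I_{\Lambda_0},\qquad D^\circ=(D-c\dv f)_+,\qquad D_\Lambda=\min(F_\Lambda,D^\circ).
$$
Then $F_\Lambda\leq D\leq cF_\Lambda+c\dv f$. Hence
\begin{equation}\label{eq-compare}
D^\circ\leq cD_\Lambda,\qquad F_\Lambda\leq D_\Lambda+c\dv f.
\end{equation}
Choose a section $\Delta_1$ of a bounded multiple of $H$ on $X$ that is divisible by $f$, is not in $\mf m$, and satisfies $\Delta_1\mf m\subset\sqrt{(Q,R)}\,\OO_X$. The sheaf $\Delta_1\cdot\nu^*\OO_{D_\Lambda}$ is killed by $\mf m$. So, up to a twist, it is $\OO_C$ for an effective Weil divisor $C$ on $\Lambda$, with $HC=O(d)$. Put $\Delta=\Delta_1^{2c}$. Then for all $n$,
\begin{equation}\label{eq-kill}
\Delta^n\mf m^{cn}\subset I_{T_n}\OO_X,\qquad \Delta^n\OO_\Lambda(-cnC)\subset I_{nD}\OO_X.
\end{equation}

We use Zariski decomposition on normal surfaces, and the vanishing of $H^1(\OO(-\lceil M\rceil))$ for a nef and big $\QQ$-divisor $M$, \cite{Sa}. Let $C+H=N+Y_0$ be the Zariski decomposition, and set $h=HN$. Then
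$$
1\leq h=O(d),\qquad N^2\geq h,\qquad CN=N^2-h.
$$
The degree of a sheaf $\mc F$ on $\Lambda$ means $c_1(\mc F)N/h$, and slopes refer to this degree.

Say that $\Lambda$ is \emph{of the first kind} if $N^2/h\to\infty$, and \emph{of the second kind} otherwise. An effective divisor $P$ on $\Lambda$ is \emph{tame} in the following cases.
\begin{enumerate}
\item[(i)] First kind: $P\leq P_1$ for a $\QQ$-divisor with $P_1N=O(h)$ and $-P_1^2\leq O(h)$.
\item[(ii)] Second kind: $PN=O(h)$ and $PH=o(d)$.
\end{enumerate}

\begin{lem}\label{lem-rr}
A semistable torsion-free sheaf $\mc F$ on $\Lambda$, of bounded rank $r$ and first Chern class $\xi$, satisfies
$$
\chi(\mc F)\leq\xi^2/2r-K_\Lambda\xi/2+O(1).
$$
For $\mc F=\OO(P)$ the two sides differ by $O(1)$.
\end{lem}

\begin{proof}
Let $\sigma$ be a bounded resolution, and let $\mc F'=\sigma^*\mc F/\text{Torsion}$. Locally over $\Lambda$, $r$ sections generate $\mc F'$ at the generic points of the exceptional curves. So $R^1\sigma_*\mc F'$ has bounded length, and $\chi(\mc F)\leq\chi(\mc F')+O(1)$. Apply Riemann--Roch and Bogomolov's inequality, which holds for semistability with respect to the nef and big class $\sigma^*N$, \cite{GKP}. By negative definiteness, the exceptional part of $c_1(\mc F')$ contributes at most $O(1)$. The last assertion follows from $\OO(P)=\sigma_*\OO(\lfloor\sigma^*P\rfloor)$.
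\end{proof}

\begin{lem}\label{lem-first}
Let $\Lambda$ be of the first kind. Sums of tame divisors are tame. Every tame $P$ satisfies $PH=o(d)$, and there is a tame $P'\geq P$ with $H^1(\OO(P'-C))=0$.
\end{lem}

\begin{proof}
Write $\xi^\perp$ for the component of a class orthogonal to $N$. Since $h^2/N^2=o(h)$, the conditions on $P_1$ say that $P_1N$ and $(P_1^\perp)^2$ are $O(h)$. Such classes form a vector space. Also $(H^\perp)^2=o(h)$, so $P_1H=o(h)$.

We claim that $Y_0^2=O(h)$. On $S$, a component $\Gamma$ of $D^\circ$ satisfies
$$
D^\circ\Gamma\geq(D-c\dv f)\Gamma\geq-O(H\Gamma).
$$
A component of $D^\circ-D_\Lambda$ satisfies $D_\Lambda\Gamma\leq F_\Lambda\Gamma\leq O(H\Gamma)$, because $I_{\Lambda_0}$ is generated in bounded degree. By \eqref{eq-compare},
$$
-D_\Lambda^2=D_\Lambda(D^\circ-D_\Lambda)-D_\Lambda D^\circ\leq O(HD_\Lambda).
$$
Every subsheaf of $\OO_{D_\Lambda}(m)$ has finite colength in some $\OO_V(V-D_\Lambda+mH)$ with $V\leq D_\Lambda$. So its Euler characteristic is at most
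$$
\tfrac12\big((D_\Lambda-V)^2-D_\Lambda^2-KV\big)+mHV\leq O(HD_\Lambda).
$$
The same bound follows for subsheaves of $\OO_C$. Moreover $HD_\Lambda\leq HC+O(1)$: the product of $\OO(-C)$, $\Delta_1|_\Lambda$ and the conductor lies in the ideal of $D_\Lambda$ in $\Lambda_0$. On the other hand, Lemma~\ref{lem-rr} and \eqref{eq-curves} give
$$
\chi\big(\OO(\lfloor Y_0\rfloor-C)/\OO(-C)\big)\geq-Y_0^2/2-O(HC+1).
$$
Thus $Y_0^2=O(HC+1)=O(h+HY_0)$. Since $(HY_0)^2\leq o(h)\,|Y_0^2|$, the claim follows.

Now let $P\leq P_1$ be as in the definition. By the claim, $(C-P_1)^2$ and $(C-P_1)N$ both equal $N^2+O(h)$. So $C-P_1$ is big. Let $M+Y$ be its Zariski decomposition. From
$$
(C-P_1)^2\leq M^2\leq(MN)^2/N^2,\qquad MN\leq(C-P_1)N,
$$
both $M^2$ and $MN$ equal $N^2+O(h)$. Hence $YN$ and $Y^2$ are $O(h)$. The divisor $P'=\lfloor P_1+Y\rfloor$ is tame, and $C-P'=\lceil M\rceil$.
\end{proof}

For either kind, bounded effective divisors are tame. If $P$ is tame, then $P-mH$ has no sections for some fixed $m$, since $PN=O(h)$. Restricting repeatedly to a general member of $|H|$ gives, for all fixed $m$,
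\begin{equation}\label{eq-tame}
h^0(\OO(P+mH))=o(d),\qquad h^2(\OO(mH-P))=o(d).
\end{equation}

The sequences of rational functions on $\Lambda$ with tame polar divisor, modulo the ultrafilter, form a field $\FF$. Trivialize $\OO(H)$ generically by a general linear form on $\PP^2$. Then $Q$, $R$ and $\Delta$ lie in $\FF[y,z]$. Let $F\leq nD$ be a divisor supported on $D$. Define $\mf c(F)$ to be the set of $\phi\in\FF[y,z]$ such that, for some tame $P$ and some fixed $j$,
$$
\ord(\Delta^j\phi)+\ord P\geq\ord F\quad\text{at every generic point of }\nu^{-1}D.
$$
This is an ideal containing $Q^n$, $R^n$ and $\mf m^{cn}$. For $F\geq0$ the condition says, after enlarging $P$, that $\Delta^j\phi\,\OO(-P)\subset I_F\OO_X$.

\begin{prop}\label{prop-first}
If $\Lambda$ is of the first kind, then $\mf c(nD)$ has colength at most $cn$ and is not contained in $\mf m^2$.
\end{prop}

\begin{proof}
Set $\mf a_j=\mf c(nD-jF_\Lambda)$. Then $\mf a_{cn}$ is the unit ideal. Since $I_{\Lambda_0}\OO_X\subset\mf m$, we have $(\mf a_j:\mf m)\subset\mf a_{j+1}$. It suffices to prove $\dim_\FF\mf a_{j+1}/\mf a_j\leq1$. Indeed, the socle series of $\FF[y,z]/\mf a_0$ then has one-dimensional factors, so its maximal ideal is principal.

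Let $\phi_1,\phi_2\in\mf a_{j+1}$. For suitable $l$ and tame $P$, the elements $\Delta^l\phi_a/Q^n$ are sections of $\OO(P)\otimes_{\OO_{\PP^2}}\OO_S((j+1)F_\Lambda)$. Here and below, multiples of $H$ are absorbed in $P$. Restrict these sections to $F_\Lambda$. A power of a general form of bounded degree in $I_{\Lambda_0}$ embeds $\OO_{F_\Lambda}((j+1)F_\Lambda)$ in a twist of $\OO_{F_\Lambda}$. Next restrict to $D_\Lambda$ and multiply by $\Delta_1$. The results are sections of $\OO(P)/\OO(P-C)$.

By Lemma~\ref{lem-first}, after enlarging $P$ they lift to $f_1,f_2\in H^0(\OO(P))\subset\FF$. By \eqref{eq-compare}, an element sent to zero by this procedure lies in $\mf a_j$. So $f_2\phi_1-f_1\phi_2\in\mf a_j$, and $\phi_1\in\mf a_j$ if $f_1=0$.
\end{proof}

For components of the second kind, slopes take the place of the vanishing theorem. Let $\deg\Delta$ be the multiple of $H$ of which $\Delta$ is a section. Fix an integer
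$$
c_0>\deg\Delta+c\deg\OO(C)+|\deg\omega_\Lambda|
$$
for all such components. By Serre duality,
\begin{equation}\label{eq-h2}
H^2\big(\mc F\otimes\OO((m+c_0n-n\deg\Delta)H-cnC)\big)=0\quad\text{if }\mu_{\min}(\mc F)\geq-m.
\end{equation}

\begin{lem}\label{lem-hn}
Let $\Lambda$ be of the second kind. Let $\mc F\subset\OO(P)^r$, with $P$ tame and $r$ fixed. Assume $c_1(\mc F)N=O(h)$, $c_1(\mc F)H=o(d)$ and $h^1(\mc F)=o(d)$. Then the generic fibers of the Harder--Narasimhan filtration of $\mc F$ are defined over $\FF$.
\end{lem}

\begin{proof}
Let the factors have ranks $r_j$ and classes $\xi_j$. The numbers $\mu_j=\xi_jN/r_j$ are decreasing and are $O(h)$. Put $a_j=\xi_jH/h$. The partial sums of the $a_j$ are at most $o(d)/h$, and their total is $o(d)/h$. Summation by parts gives $\sum a_j\mu_j\leq o(d)$. The class $\xi_j-a_jN$ is orthogonal to $H$, so its square is nonpositive. By Lemma~\ref{lem-rr} and \eqref{eq-curves},
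$$
-o(d)\leq\sum\frac{\xi_j^2}{2r_j}\leq\sum a_j\mu_j-N^2\sum\frac{a_j^2}{2r_j}.
$$
Hence $a_j^2h=o(d)$, and $\xi_jH=o(d)$. So the Pl\"ucker coordinates of each step of the filtration are sections of a tame divisor.
\end{proof}

\subsection*{Tame schemes}
Choose for each $\Lambda$ an ideal $\mf z\subset\FF[y,z]$ containing $Q^n$, $R^n$ and $\mf m^{cn}$. These ideals determine a subscheme $Z\subset T_n$ of pure dimension $2$ without embedded points, possibly empty. Call it a \emph{tame scheme of level $n$}. Call it \emph{adapted} if $\mf z=\mf c(nD)$ for every $\Lambda$ of the first kind. Set
$$
G=\dv I_Z,\qquad B=nD-G\geq0.
$$

The bundle $\mc E=\OO_X/\mf m^{cn}$ on $\Lambda$ is a sum of line bundles $\OO(-jH)$ with $0\leq j<cn$. Let $\mc J\subset\mc E$ be the saturated subsheaf defined by $\mf z$, and let $\mc G=\mc E/\mc J$. A basis and a system of equations over $\FF$ give generically bijective maps
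\begin{equation}\label{eq-sandwich}
\OO(-P)^a\to\mc J,\qquad \mc G\to\OO(P)^b,\qquad P\text{ tame}.
\end{equation}
At the generic points of $\nu^{-1}Z$ one sees that $\Delta^n\mc J\subset I_Z\OO_X$. In particular, $\mf z\subset\mf c(G)$.

By \eqref{eq-kill}, the trace of $\nu$ defines a map
$$
\tau:\rho_*\mc E(-n\deg\Delta)\to\pi_*\OO_{T_n},\qquad\phi\mapsto\Tr(\Delta^n\phi).
$$
At the generic point of $\Lambda_0$ it is the quotient map times a unit. At the other generic points it is zero. It sends $\mc J$ into $I_Z$, and $\OO(-cnC)\mc E$ into $I_{nD}$.

\begin{lem}\label{lem-tame}
Let $Z$ be tame of level $n$, and let $m$ and $l$ be fixed.
\begin{enumerate}
\item[(i)] The numbers $h^0(\OO_Z(m))$, $h^1(\OO_Z(m))$ and $h^0(\OO_{Z\cap T_l}(m))$ are $o(d)$.
\item[(ii)] If $0\leq F\leq nD$ and $\mf z\subset\mf c(F)$ for all $\Lambda$, then $H(F-G)_+=o(d)$.
\item[(iii)] If $Z$ is adapted and $\mu_{\min}(\mc J)\geq-m$ for all $\Lambda$ of the second kind, then $h^1(I_Z\OO_{nD}(m+c_0n))=o(d)$.
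\end{enumerate}
\end{lem}

\begin{proof}
A generically surjective map of two-dimensional sheaves is surjective on $H^2$. Also $H^1(\OO_{T_n}(m))=0$ for all $m$.

(i) The inclusion $\pi_*\OO_Z\subset\bigoplus_\Lambda\rho_*\mc G$, with \eqref{eq-sandwich} and \eqref{eq-tame}, bounds $h^0$. Through $\tau$, finitely many sheaves $\rho_*\OO(-P)$ generically generate $I_Z/I_{T_n}$. This bounds its $h^2$, and hence $h^1(\OO_Z(m))$. The same argument applies to the kernel of the map
$$
(Q^l,R^l):\OO_{T_n}(-lq)\oplus\OO_{T_n}(-l\deg R)\to\OO_Z,
$$
since that kernel is generically defined over $\FF$. This bounds $h^1$ of the image, and hence $h^0$ of the cokernel.

(ii) The kernel of $I_Z/I_{T_n}\to\OO_F$ is again generically generated by sheaves $\rho_*\OO(-P)$. Since $\OO(-P)$ contains $\OO(-(PH)H)$, this kernel has degree at least $-o(d)$ on $\PP^2$. So the image has degree $o(d)$. The divisor of the image is $(F-G)_+$.

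(iii) By (i), it suffices to bound $h^2$ of $(I_Z\cap I_{nD})/I_{T_n}$. Along a component of the first kind, this sheaf is generically generated by sheaves $\rho_*\OO(-P)$. Along one of the second kind, it is generically generated by $\tau(\OO(-cnC)\mc J)$. Apply \eqref{eq-tame} and \eqref{eq-h2}.
\end{proof}

Proposition~\ref{prop-first} covers the part of $nD$ that lies on components of the first kind. The next proposition spreads the covering to the other components, using the ampleness of $D$.

\begin{prop}\label{prop-cover}
For every $\epsilon>0$ there is a constant $A$ with the following property. For every $n$ there is an adapted tame scheme of level $n$ with
$$
\deg Z\leq An,\qquad HB\leq\epsilon nd+o(d),
$$
such that $\deg\mc G\leq An^2$ and $\mu_{\min}(\mc J)\geq-3cn$ for all $\Lambda$ of the second kind.
\end{prop}

\begin{proof}
Set $c_1=3c+c_0+3$. For any such scheme, Lemmas~\ref{lem-tame}(iii) and~\ref{lem-num} give
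\begin{align}
Gv+v^2/2&\leq c_1nHv+o(d)\qquad(0\leq v\leq B),\label{eq-G}\\
\|B\|^2+LB&\leq2c_1nHB+o(d).\label{eq-B}
\end{align}
In particular $LB=O(d)$, so $B^2\leq(LB)^2/L^2=o(d)$.

For $\epsilon=q$, take $\mf z=(1)$ on the components of the second kind and use Proposition~\ref{prop-first}. It now suffices to pass from $\epsilon$ to $(1-q/2c_1)\epsilon$. Let $\theta$ be the reciprocal of a large integer, to be chosen independently of $n$. Let $Z'$ be a scheme of level $n'=n/\theta$ for $\epsilon$, with associated $G'$, $B'$, $\mc J'$ and $\mc G'$.

\smallskip\noindent\textbf{Construction of $Z$.}
In this part the implied constants are independent of $n$. For $\Lambda$ of the second kind, define an ideal
$$
\mc I=\ker\big(\Delta^n:\mc E\to\nu^*\OO_{Z'\cap T_n}(n\deg\Delta)\big).
$$
By Lemma~\ref{lem-tame}(i), $h^0(\mc E/\mc I(m))=o(d)$. Hence $h^1(\mc I(m))=o(d)$.

Generically, $\mc I$ is the ideal $\mc I'$ generated by $Q^n$, $R^n$ and the image of $\mc J'$. The sheaf $\mc E/\mc I'$ is the quotient of $\mc G'$, which has rank $O(n)$, by a subsheaf generated in degree $O(n)$. The sheaf $\mc I'/(\mc I\cap\mc I')$ is killed by $\Delta^{n'}$ and by $\mf m^{cn}$, and so by $(\Delta|_\Lambda)^{(c+1)n'}$. At a point of codimension one of $\Lambda$, it is a subquotient of $\nu^*\OO_{Z'}$, which is free of rank $\deg Z'$. So its divisor is at most $O(n^2)\dv(\Delta|_\Lambda)$. Together these facts give
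$$
\operatorname{rank}\mc E/\mc I=O(n),\qquad \deg\mc E/\mc I\leq O(n^2),\qquad c_1(\mc I)H=o(d).
$$

Let $\mc I_1$ be the step of the Harder--Narasimhan filtration of $\mc I$ with slopes at least $-2cn$. It is defined over $\FF$ by Lemma~\ref{lem-hn}. If $r$ is the rank of $\mc I/\mc I_1$, then
$$
-cn\,(r+O(n))\leq\deg\mc E/\mc I_1\leq O(n^2)-2cnr.
$$
So $\mc E/\mc I_1$ has rank $O(n)$ and degree at most $O(n^2)$.

Let $\mc I_2$ be the saturation in $\mc I$ of the ideal generated by $\mc I_1$, $Q^n$ and $R^n$. Let $\mc J$ be its saturation in $\mc E$. Both have $\mu_{\min}\geq-3cn$. Hence $\mc G=\mc E/\mc J$ also has rank $O(n)$ and degree at most $O(n^2)$. This defines an adapted tame scheme $Z$ with all the required properties except the bound on $HB$.

\smallskip\noindent\textbf{The bound on $HB$.}
Let $\mc B\subset\OO_{nD}$ be the sum of the images of the sheaves $\tau(\mc I_2)$, and let $W$ be its divisor. Since $\mc I/\mc I_2\subset\mc G$, we have $h^1(\mc I_2(m))=o(d)$. With \eqref{eq-h2} this gives
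$$
h^1(\mc B(3cn+c_0n))=o(d).
$$
The trace form is perfect up to the discriminant of $\rho$, which is bounded. So $\mf z\subset\mf c(nD-W)$ for all $\Lambda$, and Lemma~\ref{lem-tame}(ii) gives $HB\leq HW+o(d)$.

The sheaf $\mc B$ has finite colength in $\OO_W(W-nD)$. By the definition of $\mc I$, it lies in the image of $\OO_S(-G')$ in $\OO_{nD}$. That image is $\OO_{(nD-G')_+}(-G')$. So $W\leq(nD-G')_+$, and $\mc B$ also has finite colength in $\OO_W(-G'')$, where $G''=\max(G',nD-W)$. Lemma~\ref{lem-num} applies to both descriptions.

Put
$$
u=G'/n',\qquad b=B'/n',\qquad w=W/n,\qquad t=(\theta(D-w)-u)_+,
$$
so that $G''=n'(u+t)$. For the rest of the proof, divide intersection numbers by $d$ and drop the terms $o(1)$. The implied constants now depend only on $q$ and $c_1$. By \eqref{eq-B} and Lemma~\ref{lem-num}, $\|b\|$ and $\|w\|$ are $O(1)$, and $(u+t)w\leq O(\theta)$.

We have $0\leq t\leq b$ and $Ht\leq\theta q$. So \eqref{eq-plus} and \eqref{eq-G} give
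$$
-t^2\leq ut+\theta wt\leq c_1Ht-t^2/2+\theta\|w\|\|t\|.
$$
Thus $\|t\|^2=O(\theta)$, and $uw\leq O(\sqrt\theta)$.

Along the components of $w$ we have $u\leq\theta D$. So $v=b-(1-\theta)w$ satisfies $0\leq v\leq b$. Applying \eqref{eq-G} to small multiples of $v$ gives $uv\leq c_1Hv$. Also $ub=qHb-b^2\geq qHb$. Therefore
$$
qHb-O(\sqrt\theta)\leq c_1\big(Hb-(1-\theta)Hw\big).
$$
Hence $Hw\leq(1-q/c_1)\epsilon+O(\sqrt\theta)$, which suffices for small $\theta$.
\end{proof}

The scheme just constructed might be tangent to $S$ in every direction, and its slopes might be large. The next proposition removes both defects. For an ideal $\mf a$, write $\partial\mf a$ for the ideal generated by $\mf a$ and its derivatives along the fibers of $\pi$.

\begin{prop}\label{prop-final}
For every $\eta>0$ there are an integer $i\geq1/\eta$, an adapted tame scheme $Z$ of level $i$, and a divisor $0\leq P\leq G$ such that
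\begin{enumerate}
\item[(i)] $\deg Z\leq\eta i^2$ and $\|iD-P\|\leq\eta i\sqrt d$,
\item[(ii)] $\mu_{\max}(\mc G)\leq(c+c_0)i$ for all $\Lambda$ of the second kind, and
\item[(iii)] there is $e\leq\eta i$ with $Q^e\in\partial\mf z$ for all $\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a small $\epsilon$. For each multiple $n$ of $4$, take $Z_n$, $G_n$ and $B_n$ from Proposition~\ref{prop-cover}. Let $\Theta_n$ be the sum of those components of $D$, with their multiplicities, along which $G_n\geq nD/2$. Then $\mf c(n\Theta_n/2)$ has colength at most $An$.

\smallskip\noindent\textbf{Proof of (iii).}
The first kind is covered by Proposition~\ref{prop-first}, so let $\Lambda$ be of the second kind. By definition, $\phi\in\mf c(j\Theta_n)$ whenever $Q\phi\in\mf c((j+1)\Theta_n)$ or $\phi^2\in\mf c(2j\Theta_n)$. The monomials $y^aQ^b$ with $a\leq4A+1$ and $b<n/4$ are dependent modulo $\mf c(n\Theta_n/2)$. Dividing a relation by a power of $Q$ gives a polynomial in $y$ over $\FF[Q]$. It has bounded degree, is nonzero modulo $Q$, and its value lies in $\mf c(n\Theta_n/4)$.

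Take a second nonprincipal ultrafilter, on the integers $n$. Let $\mc V$ be the ultrapower of $\FF[[Q]]$. Let $\mf p$ be the prime ideal of sequences with $\lim\ord/n>0$. Let $\mf A\subset\mc V[y]$ consist of the sequences whose values lie in $\mf c(\lfloor\lambda n\rfloor\Theta_n)$ for some $\lambda>0$. By the preceding paragraph, $\mf A$ is the preimage of a nonzero radical ideal in $\operatorname{Frac}(\mc V/\mf p)[y]$. Such an ideal has a separable generator.

So there are $\lambda>0$ and polynomials $\Phi_n(y)$ over $\FF[[Q]]$ with the following property. For $i=\lfloor\lambda n\rfloor$, we have $\Phi_n\in\mf c(i\Theta_n)$, and $\mf c(i\Theta_n)+(\Phi_n')$ contains $Q^{o(n)}$. The derivation $Q_z\partial_y-Q_y\partial_z$ sends $\Phi_n$ to $Q_z\Phi'_n$. Thus $\partial\mf c(i\Theta_n)$ contains $Q^{o(n)}Q_z$. After decreasing $\lambda$, it likewise contains $Q^{o(n)}Q_y$. In characteristic zero, a fixed power of $Q$ lies in $(Q_y,Q_z)\FF[[y,z]]$. Hence $Q^{o(n)}\in\partial\mf c(i\Theta_n)$.

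Take one $\lambda\leq1/2$ for all $\Lambda$, and then take $n$ large. Let $Z^1$ be the adapted scheme of level $i$ defined by the ideals $\mf c(i\Theta_n)$. It satisfies (iii), and $\deg Z^1\leq An\leq\eta i^2$.

\smallskip\noindent\textbf{Proof of (ii).}
Divide $\mc G^1$ by the saturation of the ideal generated by its Harder--Narasimhan step with slopes greater than $(c+c_0)i$. This ideal is defined over $\FF$ by Lemma~\ref{lem-hn}, whose hypotheses follow from \eqref{eq-sandwich} and \eqref{eq-tame}. Repeat until no such slopes remain. The rank drops each time, so the process ends with an adapted tame scheme $Z\subset Z^1$ satisfying (ii) and (iii). The kernel $\mc K$ of $\mc G^1\to\mc G$ has $\mu_{\min}\geq c_0i$.

\smallskip\noindent\textbf{Proof of (i).}
Put $b=B_n/n$ and
$$
p=(4b-D)_+-(4b-2D)_+,\qquad P_0=iD-\lceil ip\rceil.
$$
Then $0\leq P_0\leq i\Theta_n$. By \eqref{eq-B} and \eqref{eq-cut}, $\|p\|^2=O(\epsilon)d$, with a constant depending only on $q$ and $c_1$. Rounding affects only components of multiplicity at least $n/4$ in $B_n$. Since $-\Gamma^2\leq L\Gamma$, \eqref{eq-B} gives $\|\lceil ip\rceil-ip\|^2=O(n)d$. So $\|iD-P_0\|/(i\sqrt d)$ is as small as we wish, for $\epsilon$ small and $n$ large.

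Let $V_0=(P_0-G^1)_+$ and $P_1=P_0-V_0$. By Lemma~\ref{lem-tame}(ii), $HV_0=o(d)$. By Lemma~\ref{lem-tame}(iii), $h^1(I_{Z^1}\OO_{P_0}(m))=o(d)$ for some fixed $m$. So \eqref{eq-num2} gives
$$
\|V_0\|\leq2\|iD-P_0\|+o(\sqrt d).
$$

Let $V_1=(P_1-G)_+$ and $P=P_1-V_1$. The sheaf $I_Z\OO_{P_1}$ is a quotient of $I_Z/I_{Z^1}$, whose $h^1$ is $o(d)$ by Lemma~\ref{lem-tame}(i). The kernel is generically generated by the sheaves $\tau(\OO(-ciC)\mc K)$, so its $H^2$ vanishes by \eqref{eq-h2}. Now \eqref{eq-num2} with $m=0$ gives
$$
\|V_1\|\leq2\|iD-P_1\|+7\sqrt d.
$$
This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-three}]
Fix a small $\eta$, and take $i$, $Z$ and $P$ from Proposition~\ref{prop-final}. The constants in $O(\eta)$ below are independent of $\eta$ and $i$. Set
$$
\mc T=\mc Tor_1(\OO_Z,\OO_S)=(I_Z\cap I_S)/I_ZI_S.
$$
No associated point of $Z$ lies on $S$, so $\mc Tor_2(\OO_Z,\OO_S)=0$. The Koszul complex shows that $\mc T$ has divisor $G$. By B\'ezout's theorem,
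\begin{equation}\label{eq-bezout}
\chi(\mc T)=\chi(\OO_{Z\cap S})-d\deg Z\geq\chi(\OO_G)-\eta i^2d.
\end{equation}
Consider the natural map $\mc T\to\mc N^*\otimes\OO_G\subset\OO_G(-1)^5$, followed by a general projection to $\OO_G(-1)$. Let the composite have kernel $\mc T_0$ and image $\mf b(-1)$. Let $E\leq G$ be the divisor of $\OO_G/\mf b$. It is also the divisor of $\mc T_0$. Let $\ell$ be the colength of $\mf b$ in $\OO_{G-E}(-E)$.

\smallskip\noindent\textbf{The degree of $E$.}
Set $J=\dv\partial I_Z\leq G$. We claim that
\begin{equation}\label{eq-E}
E\leq2(B+J).
\end{equation}
Work at a generic point of $G$ where $J<G$. Choose $\phi\in I_Z$ with a derivative whose order on $S$ is that of $J$, and a function $a$ whose order on $S$ is that of $B$. Then $a\phi-a'Q^i\in I_Z\cap I_S$ for some $a'$. Differentiating shows that either $E\leq B+J$ there, or $B+J\geq\min(G,(i-1)D)\geq G/2$. This proves \eqref{eq-E}.

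Differentiating the inclusion $\Delta^i\mc J\subset I_Z\OO_X$ gives $\partial\mf z\subset\mf c(J)$. So $1\in\mf c((J-eD)_+)$ for all $\Lambda$. Lemma~\ref{lem-tame}(ii), applied to the empty scheme, gives $HJ\leq eqd+o(d)$. Also $B\leq iD-P$. Therefore
$$
HE=O(\eta)\,id.
$$

Suppose $\Lambda$ is of the first kind. Then $1\in\mf c(J)$ by Proposition~\ref{prop-first}. The image in $\mc E$ of any local section of $I_Z$ is a combination of a fixed echelon basis of $\mf c(iD)$, with regular coefficients. So $1\in\mf c(B)$ as well. By \eqref{eq-E}, $1\in\mf c(E)$.

\smallskip\noindent\textbf{The Euler characteristic of $\mc T_0$.}
By self-duality of the Koszul complex,
$$
\mc T(L)=\mc Ext^1(\OO_S,\OO_Z)=\mc Hom(I_S,\OO_Z)/\OO_Z.
$$
Let $\mc F\subset\mc Hom(I_S,\OO_Z)$ be the preimage of $\mc T_0(L)$. It is a sheaf of rational functions on $Z$, and $I_E\mc F\subset\OO_Z$ off a finite set.

Put $m=(c+2c_0)i$, and let $\phi\in H^0(\mc F(-m))$. If $\Lambda$ is of the second kind, then by \eqref{eq-kill}, $\Delta^i\phi$ defines a map
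$$
\OO((m-i\deg\Delta)H-ciC)\to\mc G^{**}.
$$
This map is zero by Proposition~\ref{prop-final}(ii). If $\Lambda$ is of the first kind, then $1\in\mf c(E)$. So for a fixed $j$ and a fixed tame $P'$, $\Delta^j\phi$ defines a map $\OO(-P')\to\mc G^{**}$. Such maps form a space of dimension $o(d)$. Hence $h^0(\mc F(-m))=o(d)$.

By Lemma~\ref{lem-tame}(i), $h^0(\mc T_0(L-mH))=o(d)$. Thus
$$
\chi(\mc T_0)\leq-LE+mHE+o(d).
$$
Combining this with \eqref{eq-bezout},
$$
\ell-E(E+K)/2=\chi(\OO_G/\mf b)\leq\eta i^2d-LE+mHE+o(d).
$$
Therefore
\begin{equation}\label{eq-small}
\ell+\|E\|^2=O(\eta)\,i^2d.
\end{equation}

\smallskip\noindent\textbf{Extension to $S$.}
Let $F=(P-2E)_+$. By \eqref{eq-small} and \eqref{eq-cut}, $\|iD-F\|^2=O(\eta)i^2d$. So for small $\eta$,
\begin{equation}\label{eq-F}
HF\geq4d,\qquad F^2-2\ell\geq0.9\,(HF)^2/d.
\end{equation}
Since the projection was general, $\mc T$ maps into $\mc N^*(-E)\otimes\OO_{G-E}$. The subsheaf $\mc T_0$ is generically killed by $\OO_S(-E)$, so it maps to zero after restriction to $F$. We obtain a map $\mf b(E)\to\mc N^*(1)\otimes\OO_F$. Its image $\mc M$ projects isomorphically onto a subsheaf of $\OO_F$ of colength at most $\ell$.

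Let $\mc W(-F)\subset\OO_S^5$ be the preimage of $\mc M\subset\OO_F^5$. There is an exact sequence
$$
0\to\OO_S^5\to\mc W\to\mc M(F)\to0.
$$
So $c_1(\mc W)=F$ and $2\operatorname{ch}_2(\mc W)\geq F^2-2\ell$. Let the Harder--Narasimhan factors of $\mc W$ with respect to $H$ have ranks $r_j$ and classes $\xi_j$. All $\xi_jH$ are nonnegative, since $\mc W$ is generically globally generated. By Bogomolov's inequality and the Hodge index theorem,
$$
F^2-2\ell\leq\sum\frac{\xi_j^2}{r_j}\leq\sum\frac{(\xi_jH)^2}{r_jd}\leq\frac{\xi_1H}{r_1}\cdot\frac{HF}d.
$$
With \eqref{eq-F}, this forces $r_1=1$, $\xi_1H\geq0.9\,HF$ and $\xi_1^2\geq0.89\,(HF)^2/d$. So $\xi_1-H$ is big.

The quotient $\mc P=\OO_S^5/\mc N^*(1)$ is an extension of $\OO_S(1)$ by $\Omega_S(1)$. By construction, $\mc W(-F)$ maps into $\mc P(-F)$, which gives a map $\OO_S(\xi_1)\to\mc P$. This map is zero, because neither $\OO_S$ nor $\Omega_S$ contains a big line bundle, \cite{Bo}. Hence $\OO_S(\xi_1-F-H)\subset\mc N^*$. Since $HF\leq iqd$, Lemma~\ref{lem-line} finishes the proof.
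\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Otherwise there are a fixed $k\geq1$ and a sequence of smooth surfaces with $d\to\infty$ that are not $k$-normal. By Theorem~\ref{thm-one}, $LH=o(d^2)$. Theorem~\ref{thm-two} gives coprime forms $Q$ and $R$ of bounded positive degrees with $Qg=R$ on $S$. Then $R$ vanishes on $S\cap V(Q)$. So Theorem~\ref{thm-three} gives $\lim LH/d^2>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor-dim} and~\ref{cor-lift}]
If a smooth hyperplane section of $X$ is $j$-normal for all $j\leq k$, then $H^1(I_X(j-1))\to H^1(I_X(j))$ is surjective for these $j$. So $X$ is $j$-normal for all $j\leq k$, and Corollary~\ref{cor-dim} follows by induction on $n$.

A form $R$ as in Corollary~\ref{cor-lift} restricts on $S$ to $Qg$, with $g\in H^0(\OO_S(j))$ for some $j\leq k$. Lift $g$ to a form $g'$. Then $R-Qg'$ vanishes on $S$.
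\end{proof}

\end{document}
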